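\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{rems}{Remarks}

\title{Fourier decay for Furstenberg measures over non-archimedean local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which non-elementary random walks on $\PGL_2(K)$ with an exponential moment have a stationary measure with power Fourier decay, for every non-archimedean local field $K$. Over $\Q_p$ they all do, which answers a question of J.~Li. In general there are exactly two obstructions, one coming from closed subfields and one from logarithmic derivatives in positive characteristic. We also obtain a uniform spectral gap for twisted transfer operators, and Fourier decay for Patterson-Sullivan measures of Schottky groups and for continued fractions over finite fields.
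\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a non-archimedean local field, that is, a finite extension of $\Q_p$ or a field of Laurent series over a finite field. The group $\PGL_2(K)$ acts on $\PP(K)=K\cup\{\infty\}$. Let $\mu$ be a Borel probability measure on this group and $\Gamma$ the closed semigroup generated by its support. We call $\mu$ \emph{admissible} if it has a finite exponential moment, and $\Gamma$ is unbounded and preserves no finite non-empty subset of $\PP(K)$. There is then a unique probability measure $\nu$ on $\PP(K)$ with $\nu=\int g_*\nu\,d\mu(g)$, the \emph{Furstenberg measure}. It has no atoms, and its support $\Lambda$ is the \emph{limit set}. Given a non-trivial additive character $\psi$ of $K$, we put
\[
\widehat\nu(\xi)=\int_K\psi(\xi x)\,d\nu(x),\qquad \xi\in K.
\]

Over the real numbers, Bourgain and Dyatlov \cite{BD} obtained power Fourier decay for Patterson-Sullivan measures of Schottky groups from the discretised sum-product theorem. Li \cite{Li} proved it for Furstenberg measures of split real groups, and deduced a uniform spectral gap for the associated transfer operators. In the introduction to \cite{Li} he asks for the corresponding decay for $\SL_2(\Q_p)$ acting on $\PP(\Q_p)$. The archimedean theory also covers continued fractions \cite{Kaufman,QR,JS}, Kleinian groups \cite{LNP,BKS} and non-linear self-conformal measures \cite{AHW,BS}; see the survey \cite{Sahlsten}. On the non-archimedean side there are recent sum-product estimates \cite{Shen} and a fractal uncertainty principle \cite{BF} over $\Q_p$, but we know of no decay theorem for Furstenberg or Patterson-Sullivan measures.

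In this paper we answer Li's question, and settle the same problem over every non-archimedean local field. The difficulty in the general case is that $K$ can have many closed subfields and, in positive characteristic, closed additive subgroups of every dimension. A \emph{circle over} a closed subfield $F\subset K$ is a set $g\PP(F)$ with $g\in\PGL_2(K)$. We say that a subset of $\PP(K)$ is \emph{flat} if
\begin{itemize}
\item[(a)] it lies in a circle through $\infty$ over a proper closed subfield of $K$, or
\item[(b)] $K$ has characteristic $p>0$ and the set lies in a circle over $K^p=\{x^p:x\in K\}$.
\end{itemize}

\begin{thm}\label{thm:main}
Let $\mu$ be admissible. If $\Lambda$ is not flat, then there are $C,\varepsilon>0$ such that
\[
\abs{\widehat\nu(\xi)}\le C\abs{\xi}^{-\varepsilon}\qquad\text{for all }\xi\in K\setminus\{0\}.
\]
This is always the case when $K=\Q_p$. If $\Lambda$ is flat, then $\abs{\widehat\nu(\xi)}=1$ for an unbounded set of $\xi$.
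\end{thm}

No discreteness or separation is assumed. The estimate behind Theorem \ref{thm:main} also gives the counterpart of Li's spectral gap. We call an admissible $\mu$ \emph{generating} if $\Lambda$ lies in no circle over a proper closed subfield. This is automatic over $\Q_p$. For a unitary character $\chi$ of $K^\times$, let $Q(\chi)$ be its conductor, and let $H^\alpha_\chi$ be the space of functions on $K^2\setminus\{0\}$ which satisfy $f(tv)=\chi(t)f(v)$ and are $\alpha$-H\"older on the unit sphere.

\begin{thm}\label{thm:gap}
Let $\mu$ be a probability measure on $\GL_2(K)$ whose image in $\PGL_2(K)$ is generating, and let $P_\chi f(v)=\int f(gv)\,d\mu(g)$. There are $\alpha,C>0$ and $\omega<1$ such that
\[
\norm{P_\chi^n}_{H^\alpha_\chi\to H^\alpha_\chi}\le Q(\chi)^C\,\omega^n\qquad\text{whenever } n\ge1\text{ and }Q(\chi)\ge C.
\]
\end{thm}

We record two consequences of Theorem \ref{thm:main}. By a Schottky group we mean a discrete free subgroup of $\PGL_2(K)$ of finite rank at least two.

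\begin{cor}\label{cor:PS}
The Patterson-Sullivan measure of a Schottky group has power Fourier decay if and only if the limit set of the group is not flat.
\end{cor}

\begin{cor}\label{cor:CF}
Let $K=\F_q((1/T))$ and let $\mathcal A\subset\F_q[T]$ be a finite set of at least two non-constant polynomials. Let $\nu$ be the law of the continued fraction $[0;a_1,a_2,\dots]$, where the $a_i$ are independent and uniform in $\mathcal A$.
\begin{enumerate}
\item For odd $q$, the measure $\nu$ has power Fourier decay if and only if the products $ab$ with $a,b\in\mathcal A$ generate a dense subfield of $K$.
\item If $\mathcal A$ consists of all polynomials of degree one, then $\nu$ has power Fourier decay if and only if $q>2$.
\end{enumerate}
When there is power decay, $\nu$-almost every $x$ is normal in every base: $(b^nx)_{n\ge1}$ equidistributes in $K/\F_q[T]$ for every non-constant $b\in\F_q[T]$.
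\end{cor}

The proof follows the scheme of averaging, flattening and separation set out by Baker, Khalil and Sahlsten \cite{BKS}, which goes back to Kaufman \cite{Kaufman2}. Separation comes from the non-concentration of the poles of long words, as in \cite{BD}. We read this off from the regularity of the transposed system, as Lequen and Sahlsten do for real Schottky groups \cite{LS}. The flattening theorem of Khalil \cite{Khalil} used in \cite{BKS} concerns $\mathbb R^d$, and the main work is to replace it. We show that, for generating $\mu$, no piece of $\Lambda$ is annihilated by a character of large frequency. We then apply this at most scales, using stopping times on the Bruhat-Tits tree. The passage from oscillatory integrals to Theorem \ref{thm:gap} follows Li \cite{Li} and Dolgopyat \cite{Dolgopyat}.

\begin{rems}
\begin{itemize}
\item[(1)] Normalise the metric so that $K$ has Hausdorff dimension $1$. A circle over a non-discrete $F$ has dimension $1/[K:F]$, so there is power decay as soon as $\dim\Lambda>1/2$. The case $q=2$ of Corollary \ref{cor:CF}(2), where $\dim\Lambda=1/2$, shows that this threshold is sharp.
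\item[(2)] Suppose that $\mu$ is generating over a closed subfield $L\subsetneq K$. If $K/L$ is separable, a suitable conjugate of $\mu$ in $\PGL_2(K)$ has power decay. If $K/L$ is inseparable, no conjugate has any decay.
\item[(3)] Unboundedness is no restriction in Li's question. A bounded Zariski dense closed subsemigroup of $\SL_2(\Q_p)$ is a compact open subgroup, and the stationary measures then have locally constant densities.
\item[(4)] The exponent $\varepsilon$ is not explicit, because Lemma \ref{lem:span} is proved by compactness.
\end{itemize}
\end{rems}

\section{Preliminaries}

\subsection{The field and its tree}
Let $\OO$ be the ring of integers of $K$, $\pi$ a uniformiser and $q$ the size of the residue field, with $\abs\pi=q^{-1}$. After rescaling $\xi$ we may assume that $\psi$ is trivial on $\OO$ but not on $\pi^{-1}\OO$. Every character of $K$ has the form $x\mapsto\psi(\xi x)$. The conductor of $\chi$ is $Q(\chi)=q^m$, where $m\ge1$ is least such that $\chi$ is trivial on $1+\pi^m\OO$. Recall that $K$ has finite degree over each non-discrete closed subfield, and that $[K:K^p]=p$ in characteristic $p$.

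Vectors and matrices carry the maximum norm, and we put
\[
\kappa(g)=\log_q\big(\norm g^2/\abs{\det g}\big).
\]
The moment condition says that $\int q^{\alpha_0\kappa}\,d\mu<\infty$ for some $\alpha_0>0$. Unless stated otherwise, an element $w\in\PGL_2(K)$ is represented by a matrix of norm one, whose bottom row we denote by $(\gamma_w,\delta_w)$. Thus $\abs{\det w}=q^{-\kappa(w)}$. If $\gamma_w\ne0$, then $w$ has the \emph{pole} $a_w=-\delta_w/\gamma_w$, and
\begin{equation}\label{eq:mobius}
wz-wy=\frac{(z-y)\det w}{\gamma_w^2(z-a_w)(y-a_w)},\qquad w'(y)=\frac{\det w}{\gamma_w^2(y-a_w)^2}.
\end{equation}
An element is \emph{hyperbolic} if it is conjugate to $x\mapsto\rho x$ with $0<\abs\rho<1$. A semigroup containing two hyperbolic elements without a common fixed point is unbounded and preserves no finite non-empty set.

The balls $b+a\OO$, $a\ne0$, are the vertices of the Bruhat-Tits tree \cite{Serre}, in which each ball is joined to its $q$ maximal proper sub-balls. The group $\PGL_2(K)$ acts on the tree by isometries. We write $[w]$ for the image of the vertex $\OO$ under $w$. Its distance from $\OO$ is $\kappa(w)$. Every $w$ can be written as
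\begin{equation}\label{eq:iwasawa}
wy=b+\pi^jh(y),\qquad b\in K,\ j\in\mathbb Z,\ h\in\PGL_2(\OO),
\end{equation}
and then $[w]=b+\pi^j\OO$ and $q^{-j}=\abs{\det w}/\max(\abs{\gamma_w},\abs{\delta_w})^2$.

Below, $c$ denotes a positive constant which may change from line to line. Both $c$ and the constants in $\lesssim$ and $O(\cdot)$ may depend on $K$, $\mu$ and any parameter $\varepsilon$ that has been fixed.

\subsection{The random walk and its transpose}
Let $\mu$ be admissible, let $g_1,g_2,\dots$ be independent with law $\mu$, and put $w_t=g_1\cdots g_t$. We use the following standard facts about strongly irreducible proximal random walks over a local field; see \cite[Chapters 4, 13 and 14]{BQ} and \cite[\S4]{Aoun}.

\begin{lem}\label{lem:standard}
\begin{enumerate}
\item The semigroup $\Gamma$ contains a hyperbolic element, and every $\Gamma$-orbit in $\Lambda$ is dense in $\Lambda$.
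\item Almost surely $(w_t)_*\nu$ converges to a Dirac mass at a point $X$, which has law $\nu$. Moreover $X=w_tX_t$, where $X_t$ is the point associated with $g_{t+1},g_{t+2},\dots$.
\item There is $\lambda>0$ such that $\Prob(\abs{\kappa(w_t)-\lambda t}>\varepsilon t)\lesssim q^{-ct}$ for every $\varepsilon>0$.
\item There is $s>0$ such that $\nu\{Kv:\abs{fv}\le r\norm f\norm v\}\lesssim r^s$ for all $r>0$ and all non-zero row vectors $f$.
\end{enumerate}
\end{lem}

By (4), balls of radius $r$ have $\nu$-measure $O(r^s)$, and $\nu\{y:\abs{h(y)}>R\}\lesssim R^{-s}$ uniformly in $h\in\PGL_2(\OO)$. We refer to these bounds as \emph{regularity}. The next estimate is also well known, and we include the short proof.

\begin{lem}\label{lem:coeff}
For every $\varepsilon>0$, uniformly over unit row vectors $f$ and unit column vectors $v$,
\[
\Prob\big(\abs{fw_tv}\le q^{-\varepsilon t}\big)\lesssim q^{-ct}.
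\]
\end{lem}

\begin{proof}
We may assume that $\varepsilon<\lambda/2$, that $t$ is large, and that $\kappa(w_t)\ge\lambda t/2$. By the Cartan decomposition, $\norm{w_t-ee'}\le q^{-\lambda t/2}$ for a unit column $e$ and a unit row $e'$. Let $Y$ be a unit vector representing an independent point of law $\nu$. By Lemma \ref{lem:standard}(4) there is $c_0>0$ such that, given $w_t$, we have $\abs{e'Y}\ge c_0$ with probability at least $1/2$. If this happens and $\abs{fe}\le q^{-\varepsilon t/2}$, then
\[
\abs{fw_tY}\le c_0^{-1}q^{-\varepsilon t/2}\norm{w_tY}.
\]
Since $w_tY$ represents a point of law $\nu$, the event $\abs{fe}\le q^{-\varepsilon t/2}$ has probability $O(q^{-ct})$.

In $\PGL_2(K)$, transposition is inversion followed by a fixed conjugation, so the transpose of $\mu$ is admissible. The same argument for the transposed walk bounds the probability that $\abs{e'v}\le q^{-\varepsilon t/2}$. Outside both events, $\abs{fw_tv}=\abs{fe}\abs{e'v}>q^{-\varepsilon t}$.
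\end{proof}

\subsection{Additive span of the limit set}
Let $h\in\PGL_2(\OO)$ and let $e\ge0$ be an integer such that $h\Lambda$ meets $\pi^{-e}\OO$. Let $Y$ have law $\nu$. We denote by $\nu_{h,e}$ the law of $\pi^eh(Y)$ conditioned on $h(Y)\in\pi^{-e}\OO$. It is a probability measure on $\OO$.

\begin{lem}\label{lem:span}
Suppose that $\mu$ is generating. For every $D\ge0$ there is an integer $k_0\ge0$ such that for every $k>k_0$,
\[
\sup\big\{\abs{\widehat{\nu_{h,e}}(\xi)}:\ h\in\PGL_2(\OO),\ e\le D,\ q^{k_0}<\abs\xi\le q^k\big\}<1.
\]
\end{lem}

\begin{proof}
Choose $u\in\PGL_2(K)$ so that $\Gamma_0=u^{-1}\Gamma u$ contains $x\mapsto\rho x$ with $0<\abs\rho<1$. Put $\Lambda_0=u^{-1}\Lambda\setminus\{\infty\}$. Then $\rho\Lambda_0\subset\Lambda_0$ and $0\in\Lambda_0$. Let $F$ be the closed subfield generated by $\rho$, and let $V$ be the $F$-linear span of $\Lambda_0$.

\emph{We first show that $V=K$.} The set $E=\{z\in K:zV\subset V\}$ is an $F$-subalgebra of $K$. As $K/F$ is finite, $E$ is a closed subfield and $V$ is closed. If $g\in\Gamma_0$ and $g(0)\ne\infty$, then for $x\in\Lambda_0$,
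\[
g'(0)x=\lim_{j\to\infty}\rho^{-j}\big(g(\rho^jx)-g(0)\big)\in V.
\]
Hence $g'(0)\in E$. The set $\Gamma_0^{-1}\infty$ is infinite, so we can fix $g\in\Gamma_0$ with a pole $a\ne0,\infty$. If $g_1\in\Gamma_0$ and $x=g_1(0)\ne a,\infty$, then $g'(x)=(gg_1)'(0)/g_1'(0)\in E$. By density of the orbit of $0$ and \eqref{eq:mobius}, it follows that
\[
(x/a-1)^2\in E\qquad\text{for all }x\in\Lambda_0.
\]
Applying this to $x$ and to $\rho x$, and using $\rho\in E$, we find that $(x/a)^2\in E$ and $2x/a\in E$.

If the characteristic is not $2$, then $\Lambda_0\subset aE$. Since $\mu$ is generating, $E=K$, and so $V=K$. In characteristic $2$, the closed subfield $\{z:z^2\in E\}$ contains $a^{-1}\Lambda_0$, so it equals $K$. Thus $V$ is a vector space over the field of squares, over which $K$ has dimension two. It cannot be a line, because $\mu$ is generating. So again $V=K$.

The closed additive group generated by $\Lambda_0$ is a module over the closure of the ring generated by $\rho$. This closure is $\mathbb Z_p[\rho]$ or $\F_p[[\rho]]$, which is open in $F$. Since $\Lambda_0$ contains an $F$-basis of $K$, the group is open. Hence there is $H>0$ such that
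\begin{equation}\label{eq:open}
\abs\eta\ge H\quad\Longrightarrow\quad\psi(\eta x)\ne1\text{ for some }x\in\Lambda_0.
\end{equation}

\emph{Next we show that $\abs{\widehat{\nu_{h,e}}(\xi)}<1$ for all large $\xi$, uniformly in $h$ and $e\le D$.} Otherwise there are a fixed $e$ and sequences $h_i\to h$ and $\abs{\xi_i}\to\infty$ such that $z\mapsto\psi(\xi_iz)$ is constant on the non-empty set $h_i\Lambda\cap\pi^{-e}\OO$. The stabiliser of the set $\pi^{-e}\OO$ in $\PGL_2(\OO)$ is open, so we may assume that $U=h_i^{-1}(\pi^{-e}\OO)$ does not depend on $i$. Choose $g\in\Gamma$ with $gu(0)\in U$ and put $f_i=h_igu$. On a fixed neighbourhood of $0$, the $f_i$ map $\Lambda_0$ into $h_i\Lambda\cap\pi^{-e}\OO$ and satisfy
\[
f_i(x)=f_i(0)+f_i'(0)x+O(\abs x^2)
\]
uniformly in $i$. Also $f_i'(0)$ has a non-zero limit. Choose $j_i\to\infty$ so that $\eta_i=\xi_if_i'(0)\rho^{j_i}$ satisfies $H\le\abs{\eta_i}<H/\abs\rho$, and pass to a subsequence with $\eta_i\to\eta$. For each $x\in\Lambda_0$ and large $i$,
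\[
1=\psi\big(\xi_i(f_i(\rho^{j_i}x)-f_i(0))\big)=\psi\big(\eta_ix+O(\abs\rho^{j_i}\abs x^2)\big)=\psi(\eta x).
\]
This contradicts \eqref{eq:open}, and gives the required $k_0$.

Finally, $\widehat{\nu_{h,e}}(\xi)$ is locally constant in $(h,\xi)$, and it is defined for a compact set of $h$. So the supremum in the statement is attained.
\end{proof}

\subsection{Stopping times}
For a ball $B$ let $\tau_B=\min\{t\ge0:[w_t]\subset B\}$. For $\ell\ge1$ put
\[
B_\ell=X+\pi^\ell\OO,\qquad\sigma_\ell=\tau_{B_\ell}.
\]
The radius of $[w_{\sigma_\ell}]$ is $q^{-\ell-e_\ell}$ for an integer $e_\ell\ge0$, the \emph{overshoot}. Let $\mathcal G_\ell$ be the $\sigma$-algebra generated by $B_\ell$, $\sigma_\ell$ and $g_1,\dots,g_{\sigma_\ell}$. These $\sigma$-algebras increase with $\ell$. The walk may leave $B_\ell$ after time $\sigma_\ell$; we deal with this by including $B_\ell$ in $\mathcal G_\ell$.

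\begin{lem}\label{lem:stopping}
The times $\sigma_\ell$ are almost surely finite, and the following hold.
\begin{enumerate}
\item Given $\mathcal G_\ell$, the point $X$ is distributed as $b+\pi^\ell Z$, where $Z$ has law $\nu_{h,e_\ell}$ and $b,h$ are $\mathcal G_\ell$-measurable.
\item For every $\varepsilon>0$ there is $D$ such that $\Prob(\#\{1\le\ell\le n:e_\ell>D\}>\varepsilon n)\lesssim q^{-cn}$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $w_t$ as in \eqref{eq:iwasawa}, so that $X=b+\pi^jh(X_t)$. By Lemmas \ref{lem:standard} and \ref{lem:coeff}, outside probability $O(q^{-ct})$ we have $j\ge\lambda t/2$ and $\abs{h(X_t)}\le q^{\lambda t/4}$. In that case $[w_t]$ lies within $q^{-\lambda t/4}$ of $X$. Therefore
\begin{equation}\label{eq:time}
\Prob(\sigma_n>t)\lesssim q^{-ct}\qquad\text{for }t\ge4n/\lambda,
\end{equation}
and $\sigma_n$ is almost surely finite.

For (1), fix one of the countably many balls $B$ of radius $q^{-\ell}$. Then $\tau_B$ is a stopping time for the walk. On $\{\tau_B<\infty\}$ we have $X=w_{\tau_B}Y$, where $Y$ has law $\nu$ and is independent of the walk up to time $\tau_B$. Write $w_{\tau_B}y=b+\pi^{\ell+e}h(y)$. The event $B_\ell=B$ is exactly the event $h(Y)\in\pi^{-e}\OO$, and on it $\sigma_\ell=\tau_B$ and $e_\ell=e$. This proves (1).

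For (2), note that $\sigma_\ell\ge1$. If $\sigma_\ell=i$, then $[w_i]\subset B_\ell$ and $[w_{i-1}]\not\subset B_\ell$. So $B_\ell$ is a vertex, other than the first, of the geodesic from $[w_{i-1}]$ to $[w_i]$, which has length $\kappa(g_i)$. Thus at most $\kappa(g_i)$ levels $\ell$ have $\sigma_\ell=i$, and each of them has $e_\ell<\kappa(g_i)$. It follows that
\[
\#\{1\le\ell\le n:e_\ell>D\}\le\sum_{i\le\sigma_n}\kappa(g_i)\mathbf 1_{\{\kappa(g_i)>D\}}.
\]
Choose $D$ so that the summands have mean less than $\varepsilon\lambda/10$. Then (2) follows from \eqref{eq:time} with $t=\lceil4n/\lambda\rceil$ and Cram\'er's bound for independent variables with an exponential moment.
\end{proof}

\section{Proofs}

\subsection{Reduction to an oscillatory integral}
Both theorems rest on the following estimate for functions which are locally additive characters. We prove it in \S\ref{sec:osc}.

\begin{lem}\label{lem:osc}
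Suppose that $\mu$ is generating. Let $N\ge1$, and let $\Phi:K\to\mathbb C$ and $\eta:K\to K$ satisfy $\abs\Phi\le1$, $\abs\eta\le N$ and
\[
\abs{\eta(x)-\eta(y)}\le N\abs{x-y},\qquad\Phi(x+z)=\Phi(x)\psi(\eta(x)z)
\]
for all $x,y\in K$ and $\abs z\le N^{-1/2}$. Then
\[
\Big|\int\Phi\,d\nu\Big|\le O(N^{-c})+\nu\{\abs\eta<N^{199/200}\},
\]
with constants depending only on $K$ and $\mu$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Suppose that $\Lambda$ is not flat.} If $\mu$ is generating, apply Lemma \ref{lem:osc} with $\Phi(x)=\psi(\xi x)$, $\eta=\xi$ and $N=\abs\xi$. This covers $\Q_p$, which has no proper closed subfield.

In general, let $L$ be the closed subfield generated by the cross-ratios of points of $\Lambda$. Let $g\in\PGL_2(K)$ send $0,1,\infty$ to three points of $\Lambda$. Then $\Lambda\subset g\PP(L)$. Since $\Lambda$ has no isolated points, $L$ is not discrete, so it is a local field and $d=[K:L]$ is finite. Each element of $g^{-1}\Gamma g$ maps $0,1,\infty$ into $\PP(L)$, and hence lies in $\PGL_2(L)$. The conjugate of $\mu$ is therefore admissible and generating over $L$, with Furstenberg measure $\nu_L=g^{-1}_*\nu$. We may assume that $d>1$.

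Put $\theta=g^{-1}\infty$, with the convention $L(\infty)=L$. The circle $g\PP(L(\theta))$ contains $\Lambda$ and $\infty$, so $K=L(\theta)$ because (a) fails. In characteristic $p$ we have $L\not\subset K^p$ because (b) fails. Then $K=LK^p$, which means that $K/L$ is separable. So in every characteristic $\theta$ has $d$ distinct conjugates $\theta_1,\dots,\theta_d$ over $L$. Moreover $\psi(x)=\psi_L(\Tr_{K/L}(\beta x))$ for some $\beta\ne0$, where $\psi_L$ is a normalised character of $L$.

Until the end of this case we use the normalised absolute value of $L$, extended to its algebraic closure. On $K$ it is a fixed power of the previous one. Write $g(y)=A+B/(y-\theta)$, and let $\xi_1,\dots,\xi_d$ be the conjugates of $\beta B\xi$. Then $\abs{\widehat\nu(\xi)}=\abs{\int\psi_L(\varphi)\,d\nu_L}$, where
\[
\varphi(y)=\sum_i\frac{\xi_i}{y-\theta_i},\qquad
\varphi'(y)=-\frac{P(y)}{\prod_i(y-\theta_i)^2},\qquad
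P(y)=\sum_i\xi_i\prod_{j\ne i}(y-\theta_j)^2.
\]
The $\theta_i$ are at positive distance from $L$. So, with $N$ a large constant times $\abs\xi$, the function $\varphi'$ is bounded by $N$ and $N$-Lipschitz on $L$, and
\[
\abs{\varphi(y+z)-\varphi(y)-\varphi'(y)z}\le N\abs z^2.
\]
Thus Lemma \ref{lem:osc} applies over $L$ with $\Phi=\psi_L(\varphi)$ and $\eta=\varphi'$.

It remains to bound $\varphi'$ from below. Evaluating $P$ at $\theta_1$ shows that its largest coefficient has size $\gtrsim N$. If $P(y)=P_0\prod(y-z_j)$, this size is $\abs{P_0}\prod\max(1,\abs{z_j})$ by Gauss's lemma. Put $R=N^{1/(2400d)}$. If $\abs y\le R$ and $\abs{y-z_j}\ge1/R$ for all $j$, then $\abs{y-z_j}\ge R^{-2}\max(1,\abs{z_j})$. As $\deg P\le2d-2$, this gives
\[
\abs{\varphi'(y)}\gtrsim NR^{-6d}=N^{399/400}.
\]
The remaining $y$ have $\nu_L$-measure $O(N^{-c})$ by regularity. This proves the decay.

\emph{Suppose that $\Lambda$ is flat.} In case (a), $\nu$ is carried by a set $A+BF$ with $F$ a proper closed subfield and $B\neq0$. The closed subgroup $BF$ is not open, so its annihilator is unbounded, and $\abs{\widehat\nu}=1$ on the annihilator.

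In case (b), identify $K$ with $\F_q((\pi))$ and let $\partial=d/d\pi$. The kernel of $\partial$ is $K^p$. Every $u\in K^\times$ has the form $u_0\pi^k\prod_{i\ge1}(1-u_i\pi^i)$ with $u_i\in\F_q$. Write $c_n(x)$ for the coefficient of $\pi^{n-1}$ in $x$. For $n\ge1$,
\[
c_n(\partial u/u)=-\sum_{i\mid n,\ p\nmid i}i\,u_i^{n/i},\qquad\text{so that}\qquad c_{pn}(\partial u/u)=c_n(\partial u/u)^p.
\]
This is the classical invariance of logarithmic differentials under the Cartier operator. The characters
\[
\psi(\xi_nx)=\exp\Big(\frac{2\pi i}p\Tr_{\F_q/\F_p}\big(c_{pn}(x)-c_n(x)\big)\Big)
\]
are therefore trivial on all logarithmic derivatives. The $n$-th one is non-trivial on the ball of radius $q^{1-pn}$ about $0$, so $\abs{\xi_n}\to\infty$.

We may assume that the circle in (b) avoids $\infty$, since otherwise (a) holds. It then consists of a point $A$ and the points $A+B/(\theta-y)$ with $y\in K^p$, where $B\ne0$ and $\theta\notin K^p$. Now $\partial\theta\ne0$, and $\partial\theta/(\theta-y)$ is the logarithmic derivative of $\theta-y$. Hence $\abs{\widehat\nu(\xi_n\,\partial\theta/B)}=1$ for all $n$.
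\end{proof}

\subsection{Flattening}
The next lemma says that, once a small part of $\nu$ has been removed, its restriction to any ball has few large Fourier coefficients.

\begin{lem}[Flattening]\label{lem:flat}
Suppose that $\mu$ is generating and let $\varepsilon\in(0,1)$. There is an integer $M\ge1$ with the following property. For every $n\ge1$ there is a measure $\nu'\le\nu$ of mass $1-O(q^{-cn})$ such that, for every ball $B$ of radius $q^{-\ell}$ with $1\le\ell\le n$,
\begin{equation}\label{eq:flat}
\sum_{\zeta\in\pi^{-n}\OO/\pi^{-\ell}\OO}\Big|\int_B\psi(\zeta y)\,d\nu'(y)\Big|^{2M}\lesssim q^{3\varepsilon n}\,\nu(B)^{2M}.
\end{equation}
\end{lem}

\begin{proof}
Take $D$ from Lemma \ref{lem:stopping}(2) and then $k_0$ from Lemma \ref{lem:span}. Fix an integer $k\ge(k_0+1)/\varepsilon$. Let $\vartheta<1$ be the supremum in Lemma \ref{lem:span}, and choose $M$ with $q^k\vartheta^M\le1$. Let $\Omega$ be the event that at most $\varepsilon n$ of $e_1,\dots,e_n$ exceed $D$, and put $\nu'(A)=\Prob(\{X\in A\}\cap\Omega)$. This measure has the required mass.

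We may assume that $\nu(B)>0$. Take $2M$ independent copies of the walk, each conditioned on its limit point $X^{(i)}$ lying in $B$, and put
\[
S=X^{(1)}+\dots+X^{(M)}-X^{(M+1)}-\dots-X^{(2M)}\in\pi^\ell\OO.
\]
Let $\Omega^*$ be the event that $\Omega$ holds for every copy. By orthogonality, the left side of \eqref{eq:flat} equals
\begin{equation}\label{eq:orth}
\nu(B)^{2M}q^{n-\ell}\,\Prob\big(\{S\in\pi^n\OO\}\cap\Omega^*\big).
\end{equation}

For $j\ge\ell$ let $\mathcal F_j$ be generated by the $\sigma$-algebras $\mathcal G_j$ of all the copies. Call the level $j$ \emph{good} if at least $M$ copies have $e_j\le D$. This event and the event $S\in\pi^j\OO$ belong to $\mathcal F_j$. Given $\mathcal F_j$, the points $X^{(i)}$ are independent. They have the laws described in Lemma \ref{lem:stopping}(1), because the event $X\in B$ lies in $\mathcal G_j$. So if $j$ is good and $S\in\pi^j\OO$, Fourier inversion on $\OO/\pi^k\OO$ gives
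\begin{equation}\label{eq:step}
\Prob\big(S\in\pi^{j+k}\OO\mid\mathcal F_j\big)\le q^{-k}\big(q^{k_0}+q^k\vartheta^M\big)\le q^{-(1-\varepsilon)k}.
\end{equation}

For each residue class $r$ modulo $k$, let $G_r$ be the number of good levels $j\equiv r$ with $\ell\le j\le n-k$. Condition successively on $\mathcal F_j$ along this progression, from the last level down. Using \eqref{eq:step} at the good levels and the trivial bound at the others, we get
\[
\E\big[\mathbf 1_{\{S\in\pi^n\OO\}}\,q^{(1-\varepsilon)kG_r}\big]\le1.
\]
On $\Omega^*$ there are at most $2M\varepsilon n$ overshoots larger than $D$ among the levels up to $n$ of all the copies. So at most $2\varepsilon n$ of these levels are not good, and $kG_r\ge n-\ell-k-2\varepsilon n$ for some $r$. By Markov's inequality,
\[
\Prob\big(\{S\in\pi^n\OO\}\cap\Omega^*\big)\le k\,q^{-(1-\varepsilon)(n-\ell-k-2\varepsilon n)}\lesssim q^{-(n-\ell)+3\varepsilon n}.
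\]
With \eqref{eq:orth} this proves the lemma.
\end{proof}

\subsection{Proof of the oscillatory integral bound}\label{sec:osc}
We prove Lemma \ref{lem:osc}. We may assume that $N$ is large. Put
\[
R=N^{1/200},\qquad t=\Big\lfloor\frac{3\log_qN}{4\lambda}\Big\rfloor,\qquad w=w_t.
\]
Call $w$ \emph{good} if $R^{-1}N^{-3/4}\le\abs{\det w}\le RN^{-3/4}$ and $\abs{\gamma_w}\ge1/R$. In that case $\abs{a_w}\le R$. Call the pair $(w,y)$ \emph{good} if $w$ is good and
\begin{equation}\label{eq:good}
\abs y\le R,\qquad\abs{y-a_w}\ge1/R,\qquad\abs{\eta(wy)}\ge N/R.
\end{equation}
If $y$ has law $\nu$ and is independent of $w$, then $wy$ has law $\nu$. By Lemmas \ref{lem:standard} and \ref{lem:coeff}, the pair fails to be good with probability at most
\begin{equation}\label{eq:bad}
O(N^{-c})+\nu\{\abs\eta<N/R\}.
\end{equation}

The local frequency of $\Phi\circ w$ at $y$ is $\zeta(w,y)=\eta(wy)w'(y)$. For a good pair, \eqref{eq:mobius} gives
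\begin{equation}\label{eq:size}
\abs{w'(y)}\le R^5N^{-3/4},\qquad R^{-4}N^{1/4}\le\abs{\zeta(w,y)}\le R^5N^{1/4}.
\end{equation}
If $w$ is good and both $y$ and $z$ satisfy the first two conditions in \eqref{eq:good}, it also gives
\begin{equation}\label{eq:close}
\abs{wz-wy}\le R^6N^{-3/4}\le N^{-1/2},\qquad\abs{\eta(wz)-\eta(wy)}\le R^6N^{1/4}.
\end{equation}

Choose $r=q^{-\ell}$ with $r\le N^{-1/6}<qr$. Suppose that $(w,y)$ is good and $\abs{z-y}\le r$. Then $(w,z)$ is good by \eqref{eq:close}. The ratio $(y-a_w)/(z-a_w)$ is within $Rr$ of $1$. So \eqref{eq:mobius}, \eqref{eq:size} and \eqref{eq:close} give
\begin{align*}
\abs{\eta(wy)(wz-wy)-\zeta(w,y)(z-y)}&\le R^6N^{1/4}r^2\le1,\\
\abs{\zeta(w,z)-\zeta(w,y)}&\le\max\big(R^6N^{1/4}r,\ R^{11}N^{-1/2}\big)\le1/r.
\end{align*}
Consequently
\begin{equation}\label{eq:linear}
\Phi(wz)=\Phi(wy)\,\psi\big(\zeta(w,y)(z-y)\big).
\end{equation}
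Moreover, for fixed $w$, both the goodness of $(w,y)$ and the class of $\zeta(w,y)$ modulo $\pi^{-\ell}\OO$ depend only on the ball $B$ of radius $r$ containing $y$.

Let $n=\lceil\log_qN\rceil$. For such a ball $B$ with $\nu(B)>0$ and for $\zeta\in\pi^{-n}\OO/\pi^{-\ell}\OO$, let $p_B(\zeta)$ be the probability that $(w,y)$ is good and $\zeta(w,y)$ lies in the class $\zeta$, where $y\in B$.

\begin{lem}[Non-concentration]\label{lem:NC}
There is $c_1>0$, depending only on $K$ and $\mu$, such that
\[
\sum_B\nu(B)\sum_\zeta p_B(\zeta)^2\lesssim N^{-c_1}.
\]
\end{lem}

\begin{proof}
Let $\tilde w$ be an independent copy of $w$, and write $a=a_w$ and $\tilde a=a_{\tilde w}$. The sum is the expectation of $\nu(\mathcal Y)$, where $\mathcal Y$ is the set of $y$ such that $(w,y)$ and $(\tilde w,y)$ are good and $\abs{\zeta(w,y)-\zeta(\tilde w,y)}\le1/r$.

If $\abs{a-\tilde a}<R^{-2}$, then $\abs{\gamma_w\tilde a+\delta_w}<R^{-2}$. Given $\tilde w$, this has probability $O(N^{-c})$ by Lemma \ref{lem:coeff}. So fix good $w,\tilde w$ with $\abs{a-\tilde a}\ge R^{-2}$ and $\mathcal Y\neq\emptyset$, and put $\Delta=R^4N^{-1/12}$.

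By \eqref{eq:size}, $\zeta(w,y)/\zeta(\tilde w,y)=1+O(\Delta)$ on $\mathcal Y$. Fix $y_0\in\mathcal Y$. By \eqref{eq:close}, $\eta(wy)/\eta(wy_0)=1+O(\Delta)$ on $\mathcal Y$, and likewise for $\tilde w$. With $m(y)=(y-\tilde a)/(y-a)$, formula \eqref{eq:mobius} now gives
\[
\big(m(y)/m(y_0)\big)^2=1+O(\Delta)\qquad(y\in\mathcal Y).
\]
So $m(y)/m(y_0)$ is within $O(\Delta^{1/2})$ of $1$ or of $-1$. If $y,z\in\mathcal Y$ correspond to the same sign, then
\[
R^{-4}\abs{y-z}\le\frac{\abs{\tilde a-a}\abs{y-z}}{\abs{y-a}\abs{z-\tilde a}}=\Big|\frac{m(y)}{m(z)}-1\Big|\lesssim\Delta^{1/2}.
\]
Thus $\mathcal Y$ is covered by two balls of radius $O(R^6N^{-1/24})=O(N^{-1/100})$, and regularity finishes the proof.
\end{proof}

We may assume that $c_1<1$. Apply Lemma \ref{lem:flat} with $\varepsilon=c_1/6$, and put
\[
I_B(\zeta)=\frac1{\nu(B)}\Big|\int_B\psi(\zeta y)\,d\nu'(y)\Big|,\qquad J=\sum_B\nu(B)\sum_\zeta p_B(\zeta)I_B(\zeta).
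\]
By stationarity, $\int\Phi\,d\nu=\E\int\Phi(wy)\,d\nu(y)$. Replace $\nu$ by $\nu'$ on the right, discard the pairs which are not good using \eqref{eq:bad}, and use \eqref{eq:linear} on each ball. This gives
\[
\Big|\int\Phi\,d\nu\Big|\le J+O(N^{-c})+\nu\{\abs\eta<N/R\}.
\]
The weights $\nu(B)p_B(\zeta)$ have total mass at most one. By H\"older's inequality and then Cauchy-Schwarz,
\[
J^{2M}\le\Big(\sum_{B,\zeta}\nu(B)p_B(\zeta)^2\Big)\Big(\sum_{B,\zeta}\nu(B)I_B(\zeta)^{2M}\Big)\lesssim N^{-c_1}N^{c_1/2}.
\]
This completes the proof of Lemma \ref{lem:osc}, and so of Theorem \ref{thm:main}.

\subsection{The spectral gap}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Write $Q=Q(\chi)$, which we assume to be large, and $P=P_\chi$. Let $[f]$ be the $\alpha$-H\"older seminorm on the unit sphere and put $\norm f_*=\norm f_\infty+Q^{-2\alpha}[f]$. By homogeneity,
\begin{equation}\label{eq:holder}
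\abs{f(v+z)-f(v)}\le[f]\,(\norm z/\norm v)^\alpha\qquad\text{if }\norm z<\norm v.
\end{equation}
Rescaling a matrix $g$ multiplies $f\circ g$ by a number of modulus one, so in pointwise estimates we may take $\norm g=1$. Put $t=\lceil6\lambda^{-1}\log_qQ\rceil$. We will show that, for a suitable fixed $\alpha$,
\begin{equation}\label{eq:contract}
\norm{P^{2t}f}_*\lesssim Q^{-c}\norm f_*.
\end{equation}

\emph{The H\"older seminorm.} Let $v,v'$ be unit vectors, let $\delta=\norm{v-v'}$, and put $A(g,v)=1/\norm{gv}\le q^{\kappa(g)}$. Write $g(v'-v)=u\,gv+z$, where $u\in K$ and $z$ vanishes in a coordinate in which $gv$ is largest. Then $\abs u\le\delta A$, and taking the wedge product with $gv$ gives
\[
\norm z/\norm{gv}\le\delta q^{-\kappa(g)}A^2\le\delta A.
\]
If $\delta A\le1/Q$, then $\chi(1+u)=1$ and \eqref{eq:holder} applies. Otherwise we use $\abs{f(gv')-f(gv)}\le2\norm f_\infty(Q\delta A)^\alpha$. Hence
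\begin{equation}\label{eq:LY}
[P^nf]\le2Q^\alpha\norm f_\infty\sup_v\E\,A(w_n,v)^\alpha+[f]\sup_v\E\big(q^{-\kappa(w_n)}A(w_n,v)^2\big)^\alpha.
\end{equation}
Both integrands are at most $q^{\alpha\kappa(w_n)}$, so
\begin{equation}\label{eq:crude}
\norm{P^nf}_*\le3\big(\E\,q^{\alpha\kappa(g_1)}\big)^n\norm f_*.
\end{equation}

Take $n=2t$. By Lemmas \ref{lem:standard} and \ref{lem:coeff} there is $c_2>0$, independent of $\alpha$, such that $A(w_n,v)\le Q^{1/2}$ and $q^{-\kappa(w_n)}\le Q^{-2}$ outside probability $O(Q^{-c_2})$. Since $n\lesssim\log Q$, we can fix $\alpha>0$ so small that $\E\,q^{2\alpha\kappa(w_n)}\le Q^{c_2/2}$. By Cauchy-Schwarz, the exceptional event then contributes $O(Q^{-c_2/4})$ to both expectations in \eqref{eq:LY}. It follows that $Q^{-2\alpha}[P^{2t}f]\lesssim Q^{-c}\norm f_*$.

\emph{The supremum norm.} We have $P^{2t}f(v)=\E f(wgv)$, where $w$ and $g$ are independent copies of $w_t$. Let $x\in\PP(K)$ be the point represented by $gv$. Let $Y$ be an independent point of law $\nu$, so that $y=gY$ has law $\nu$. Put $R=Q^{1/2000}$, and now call $w$ good if $q^{-\kappa(w)}\le Q^{-5}$ and $\abs{\gamma_w}\ge1/R$. Outside probability $O(Q^{-c})$,
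\[
w\text{ is good},\qquad\abs{y-a_w}\ge1/R,\qquad\abs{x-y}\le Q^{-3}.
\]
For the last bound, represent $Y$ by a unit vector. Then $\abs{x-y}\le\abs{\det g}/\abs{(gv)_2(gY)_2}$, and by Lemma \ref{lem:coeff} both second coordinates are at least $1/Q$ outside probability $O(Q^{-c})$.

On this event $\chi(x-a_w)=\chi(y-a_w)$. With $e_1=(1,0)$, we also have
\[
w(x,1)=(x-a_w)\,we_1-(\det w/\gamma_w)\,e_1,
\]
where the second term is at most $R^3Q^{-5}\le Q^{-4}$ times the first in norm. By \eqref{eq:holder},
\[
\abs{P^{2t}f(v)}\le\int\Big|\E\big[\mathbf 1_{\{w\text{ good}\}}f(we_1)\chi(y-a_w)\big]\Big|\,d\nu(y)+O(Q^{-c})\norm f_*.
\]
Apply Cauchy-Schwarz in $y$ and expand the square. As in Lemma \ref{lem:NC}, two independent copies of $w$ are good and have poles within $1/R$ of each other with probability $O(Q^{-c})$. It is therefore enough to prove that
\begin{equation}\label{eq:charsum}
\Big|\int\chi\Big(\frac{y-a}{y-\tilde a}\Big)\,d\nu(y)\Big|\lesssim Q^{-c}\qquad\text{if }\abs a,\abs{\tilde a}\le R,\quad\abs{a-\tilde a}\ge1/R.
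\end{equation}

On the ball $\abs z\le Q^{-1/2}$, the function $\chi(1+z)$ is an additive character. So it equals $\psi(bz)$ for some $b$ with $\abs b=Q$. On the set where $\abs{y-a},\abs{y-\tilde a}\ge1/R$, put
\[
\Phi(y)=\chi\Big(\frac{y-a}{y-\tilde a}\Big),\qquad\eta(y)=\frac b{y-a}-\frac b{y-\tilde a},
\]
and put $\Phi=0$ and $\eta=0$ elsewhere. The hypotheses of Lemma \ref{lem:osc} hold with $N=QR^2$. If $y$ lies in this set and $\abs y\le R$, then $\abs{\eta(y)}\ge QR^{-3}\ge N^{199/200}$. The other $y$ have measure $O(Q^{-c})$. This proves \eqref{eq:charsum}, and with it \eqref{eq:contract}.

For large $Q$ we can absorb the constant in \eqref{eq:contract} by decreasing $c$. Write a general $n$ as $2tj+n'$ with $0\le n'<2t$. Apply \eqref{eq:contract} $j$ times and \eqref{eq:crude} once. Since $t$ is comparable to $\log Q$, and $\norm\cdot_*$ is within a factor $Q^{2\alpha}$ of the usual H\"older norm, the theorem follows.
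\end{proof}

\subsection{Schottky groups and continued fractions}

\begin{proof}[Proof of Corollary \ref{cor:PS}]
Let $G$ be the group, $\Lambda_G$ its limit set and $m$ its Patterson-Sullivan measure. The flat case of Theorem \ref{thm:main} used only the support of the measure, so we may assume that $\Lambda_G$ is not flat.

First, no non-empty relatively open part $\Lambda_G\cap U$ is flat. Indeed, suppose that it lies in a circle $\mathcal C$, and take $g\in G$ with attracting fixed point in $U$. For large $j$, the map $g^j$ sends three given points of $\Lambda_G\cap U$, other than its repelling point, back into this set. So $g^j\mathcal C=\mathcal C$. It follows that $\mathcal C$ contains every point of $\Lambda_G$ except possibly the repelling point, and hence all of $\Lambda_G$.

Let $\mathcal T$ be the union of the geodesics of the tree with both ends in $\Lambda_G$. Then $G$ acts freely on $\mathcal T$, and $G\backslash\mathcal T$ is a finite connected graph with all degrees at least two which is not a cycle. The measure $m$ belongs to a conformal density $(m_x)$ indexed by the vertices \cite{Coornaert}. These measures have support $\Lambda_G$ and no atoms, they satisfy $g_*m_x=m_{gx}$, and $dm_x/dm_{x'}$ is an exponential of the Busemann function, which is locally constant.

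For an oriented edge $e$ of $\mathcal T$ with origin $x$, let $U_e\subset\PP(K)$ be the compact open set of ends of rays starting with $e$. Let $m_e$ be the normalised restriction of $m_x$ to $U_e$. Then
\[
g_*m_e=m_{ge},\qquad m_e=\sum_{e'}p(e,e')\,m_{e'}.
\]
Here $e'$ runs over the non-backtracking continuations of $e$ in $\mathcal T$, and the $p(e,e')$ are positive $G$-invariant transition probabilities. The induced Markov chain on the oriented edges of $G\backslash\mathcal T$ is finite and irreducible.

Fix $e$ and run the chain from $e$ until it first returns to the orbit $Ge$, say at $ge$. The law $\mu$ of $g$ has an exponential moment, and $m_e$ is $\mu$-stationary. Each such $g$ translates along an axis through $e$, in the direction of $e$. These axes cannot all coincide, for then $m_e$ would be a Dirac mass. In a discrete group, distinct axes have no common end. So $\mu$ is admissible. Applying Theorem \ref{thm:main} to its conjugates, we see that every $m_{ge}$ with $g\in G$ has power decay.

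Finitely many sets $U_{ge}$ cover $\Lambda_G$. Hence $m$ is a finite linear combination of restrictions of the $m_{ge}$ to balls and to complements of balls. Restricting to a ball replaces the Fourier transform by an average of bounded translates, with coefficients of modulus one, so it preserves power decay. Thus $m$ has power decay.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CF}]
The maps $g_a(x)=1/(a+x)$, $a\in\mathcal A$, are hyperbolic, and no two of them share a fixed point. So $\nu$ is the Furstenberg measure of an admissible walk. Let $L$ be the closed field of cross-ratios, as in the proof of Theorem \ref{thm:main}. If $L=K$, then $\Lambda$ is not flat.

After a common conjugation, the matrices $g_a=\left(\begin{smallmatrix}0&1\\1&a\end{smallmatrix}\right)$ become scalar multiples of matrices over $L$. Therefore $L$ contains all the numbers
\[
\frac{\tr(g_{a_1})\cdots\tr(g_{a_k})\,\tr(g_{a_1}\cdots g_{a_k})}{\det(g_{a_1}\cdots g_{a_k})}.
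\]
We have $\tr g_a=a$, $\tr(g_ag_b)=ab+2$ and $\tr(g_ag_bg_c)=abc+a+b+c$. So
\[
a^2,\quad2ab,\quad abc(a+b+c)\in L\qquad\text{for all }a,b,c\in\mathcal A.
\]

Let $q$ be odd, and let $F$ be the closed subfield generated by the products $ab$. Then $F\subset L$, so there is power decay if $F=K$. For any $a_0\in\mathcal A$, every $g_a$ preserves the circle $a_0^{-1}F\cup\{\infty\}$, which therefore contains $\Lambda$. So $\Lambda$ is flat if $F\ne K$. This proves (1). It also proves (2) for odd $q$, since the products $uT^2$, $u\in\F_q^\times$, and $T(T+1)$ generate $\F_q(T)$.

Let $q>2$ be even, with $\mathcal A$ as in (2). Then $L$ contains the field of squares of $K$. For $u\in\F_q\setminus\{0,1\}$ it also contains $T(T+1)(T+u)(T+1+u)$. This polynomial has non-zero derivative, so it is not a square in $K$, and $L=K$. For $q=2$, a series $\sum_{i\ge1}x_iT^{-i}$ has all partial quotients of degree one if and only if $x_1=1$ and $x_i+x_{2i}+x_{2i+1}=0$ for all $i\ge1$, by the theorem of Baum and Sweet \cite{BaumSweet} (see also \cite{AHN}). Thus $\Lambda$ is a coset of a closed subgroup which is not open, and there is no decay.

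Finally, assume power decay, and let $\psi(\xi\,\cdot)$ be one of the countably many non-trivial characters of $K/\F_q[T]$. Since $\abs{b^i-b^j}=\abs b^{\max(i,j)}$ for $i\ne j$, the average $n^{-1}\sum_{j\le n}\psi(\xi b^jx)$ has mean square $O_{\xi,b}(1/n)$ with respect to $\nu$. As in \cite{DEL}, it tends to zero almost surely along the perfect squares $n$, and hence along all $n$. Weyl's criterion gives normality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHW} A. Algom, F. Rodriguez Hertz and Z. Wang, \emph{Polynomial Fourier decay and a cocycle version of Dolgopyat's method for self conformal measures}, arXiv:2306.01275.

\bibitem{AHN} J.-P. Allouche, G.-N. Han and H. Niederreiter, \emph{Perfect linear complexity profile and Apwenian sequences}, arXiv:2008.12160.

\bibitem{Aoun} R. Aoun, \emph{Random subgroups of linear groups are free}, Duke Math. J. 160 (2011).

\bibitem{BF} V. Badalucco and L. Franchi, \emph{Fractal uncertainty principle over $\Q_p$}, arXiv:2607.11534.

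\bibitem{BKS} S. Baker, O. Khalil and T. Sahlsten, \emph{Fourier decay from $L^2$-flattening}, arXiv:2407.16699.

\bibitem{BS} S. Baker and T. Sahlsten, \emph{Spectral gaps and Fourier dimension for self-conformal sets with overlaps}, arXiv:2306.01389.

\bibitem{BaumSweet} L. E. Baum and M. M. Sweet, \emph{Badly approximable power series in characteristic 2}, Ann. of Math. 105 (1977).

\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Ergeb. Math. Grenzgeb. 62, Springer, 2016.

\bibitem{BD} J. Bourgain and S. Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. 27 (2017).

\bibitem{Coornaert} M. Coornaert, \emph{Mesures de Patterson-Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).

\bibitem{DEL} H. Davenport, P. Erd\H{o}s and W. J. LeVeque, \emph{On Weyl's criterion for uniform distribution}, Michigan Math. J. 10 (1963).

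\bibitem{Dolgopyat} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998).

\bibitem{JS} T. Jordan and T. Sahlsten, \emph{Fourier transforms of Gibbs measures for the Gauss map}, Math. Ann. 364 (2016).

\bibitem{Kaufman} R. Kaufman, \emph{Continued fractions and Fourier transforms}, Mathematika 27 (1980).

\bibitem{Kaufman2} R. Kaufman, \emph{On Bernoulli convolutions}, Contemp. Math. 26 (1984).

\bibitem{Khalil} O. Khalil, \emph{Exponential mixing via additive combinatorics}, arXiv:2305.00527.

\bibitem{LS} F. Lequen and T. Sahlsten, \emph{Quantitative Fourier decay for Patterson-Sullivan measures of dimension larger than $1/2$}, arXiv:2607.18010.

\bibitem{Li} J. Li, \emph{Fourier decay, renewal theorem and spectral gaps for random walks on split semisimple Lie groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022); arXiv:1811.06484.

\bibitem{LNP} J. Li, F. Naud and W. Pan, \emph{Kleinian Schottky groups, Patterson-Sullivan measures, and Fourier decay}, Duke Math. J. 170 (2021).

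\bibitem{QR} M. Queff\'elec and O. Ramar\'e, \emph{Analyse de Fourier des fractions continues \`a quotients restreints}, Enseign. Math. 49 (2003).

\bibitem{Sahlsten} T. Sahlsten, \emph{Fourier transforms and iterated function systems}, arXiv:2311.00585.

\bibitem{Serre} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{Shen} J. Shen, \emph{$p$-adic sum-product, projections, and Furstenberg sets}, arXiv:2607.12251.

\end{thebibliography}

\end{document}
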